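\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fb}{\mathfrak b}
\newcommand{\err}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aex}{A^{\rm ex}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\emph{#1}}\quad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

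\begin{document}
\title{\Large\bf Macroscopic magnetostatics from Brownian currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The free energy of a body in an applied magnetic field is expected to depend on its shape, through the field that the body itself generates. We study this question for electrons and nuclei at positive temperature, interacting by Coulomb forces and with the ultraviolet-regularized quantized electromagnetic field. A representation by Brownian currents lets us exchange the Maxwell field for one that can be cut into pieces. We prove that the thermodynamic limit exists in every smooth applied field and is given by the variational principle of macroscopic magnetostatics, with a convex constitutive function. We also show that the limiting mean fields solve Maxwell's equations in the medium, and that the limit does depend on the shape. No parameter of the model is assumed small.
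\end{abstract}

\section{Motivations and outline}

The thermodynamics of magnetic bodies is built in two stages \cite{LaL}. Statistical mechanics is supposed to supply a free energy density depending on the material and on the local induction $B$. Maxwell's equations then determine $B$ from the applied field and the shape of the body. Magnetic interactions decay only like the inverse cube of the distance, so the second stage contributes at the order of the volume. To derive this scheme from a Hamiltonian one must therefore prove that a thermodynamic limit exists although it depends on the shape. Earlier work concerns three classes of models.

\medskip\noindent
I. \emph{Dipoles.}\quad Griffiths \cite{Gr} proved existence and shape independence of the limit for lattice dipoles, and Banerjee, Griffiths and Widom \cite{BGW} treated dipolar fluids. Both arguments need the applied field to vanish, and they left the case of a nonzero field open. For classical lattice dipoles that case is the subject of the recent preprint \cite{Dip}. In all these models the magnetic moments are put in by hand.

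\medskip\noindent
II. \emph{Coulomb matter in a prescribed field.}\quad Lieb and Lebowitz \cite{LLe} established the limit for quantum electrons and nuclei; see also the survey \cite{Le}. Hainzl, Lewin and Solovej \cite{HLS} added a constant or periodic magnetic field. Here the particles generate no magnetic field, and the limit is independent of the shape.

\medskip\noindent
III. \emph{Coulomb matter with the quantized field.}\quad This model contains both the spin and the orbital magnetism of the electrons, with their mutual interactions. With an ultraviolet cutoff it is stable for all charges \cite{FFG}. Lieb and Loss \cite{LLo} formulated its thermodynamic limit and proved, without applied field, a lower bound on the free energy of the order of the volume.

\medskip
In this paper we solve the problem of the applied field for model III. As far as we know, it has not been treated before. Let the particles be confined to $R\Omega$, let the applied field be $h(x/R)$, and let $G_R$ be the grand potential, with that of the free radiation subtracted. We prove in Theorem \ref{main} that
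\begin{equation}\label{formula}
\lim_{R\to\infty}\frac{G_R}{R^3}=\min_{\dv B=0}\Big\{\int_\Omega\big(g(B)-\tfrac12|B|^2\big)\,dx+\frac12\int_{\R^3}|B-h|^2dx\Big\},
\end{equation}
where $g$ is convex and depends neither on $\Omega$ nor on $h$. We also obtain the canonical free energy. The result holds at every positive temperature and for all masses, charges and chemical potentials. The ultraviolet cutoff is smooth and is kept fixed. For $h=0$ the right hand side reduces to $|\Omega|g(0)$; our concern is $h\ne0$.

There are two obstacles.
\begin{itemize}
\item[(1)] The field is quantized, fills all space, and is coupled nonlocally because of the cutoff. The free energy is a difference of two divergent quantities.
\item[(2)] Magnetic flux cannot be screened. The pieces into which the body is cut remain coupled at leading order, however large they are.
\end{itemize}

We approach both through the idea of Gubinelli and L\H{o}rinczi \cite{GL}. They attach to a Brownian path its current, that is, the work done on it by all test vector fields. The quantized field then enters only through a quadratic form $\langle C,C\rangle_W$ on currents, and the exterior of a region acts on it through a vector field tested against the current. For (1), the first fact allows us to replace the Maxwell field by any oscillator system with the same $W$. We choose the sum of a gapped lattice field, which can be localized, and a field with so few modes that it may be treated as classical. For (2), we regard the free energy of a piece as a function of the classical vector field through which the rest of the body acts on it. This gives a periodic variational problem, whose homogenization is (\ref{formula}). We do not use the rough path estimates or the cluster expansion of \cite{GL}. A loop representation of thermal electrodynamics also appears in \cite{BMR}.

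The paper is arranged as follows. Section 2 introduces the model and its representation by currents. Section 3 contains the stability estimates. In Section 4 we define the free energy of one piece and construct states that are electrically screened. Section 5 proves (\ref{formula}). In Section 6 we derive Maxwell's equations, evaluate the limit for ellipsoids, and prove that it depends on the shape.

\section{Brownian currents and thermal fields}

\subsection{Conditions on the model}

We put $\hbar=c=1$ and fix the inverse temperature $\beta>0$. There are finitely many species $s$, with masses $m_s>0$ and integer charges $z_s$. Species $0$ consists of electrons, which are spin-$\frac12$ fermions with $z_0=-1$. The other species, at least one in number, are spinless nuclei with $z_s\ge1$, either bosons or fermions. We write $N=(N_s)$ for the particle numbers and $\cN=|N|$ for their sum, and call $N$ \emph{neutral} if $z\cdot N=0$. For $\alpha>0$ and $\gamma\ge0$ let
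\begin{gather*}
T(A)=\sum_{\rm electrons}\frac{[\sigma_j\cdot(p_j+A(x_j))]^2}{2m_0}+\sum_{\rm nuclei}\frac{(p_j-z_jA(x_j))^2}{2m_j},\\
V^\gamma=\alpha\sum_{i<j}z_iz_j\frac{e^{-\gamma|x_i-x_j|}}{|x_i-x_j|},\qquad V=V^0 .
\end{gather*}
Containers are bounded open sets with Dirichlet conditions. Operators and inequalities between them are understood as quadratic forms.

\begin{definition}
A \emph{bath} consists of a real positive definite $d\times d$ matrix $\omega$ and smooth divergence-free vector fields $u_1,\dots,u_d$. Its energy and vector potential act on $L^2(\R^d,dQ)$ by
\[
H_\omega=d\Gamma(\omega)=\tfrac12\big(\langle P,\omega P\rangle+\langle Q,\omega Q\rangle-\Tr\omega\big),\qquad A(x)=\sum_mQ_mu_m(x),
\]
where $P=-i\nabla_Q$. Its \emph{covariance} is
\[
W_\nu(x,y)=\sum_{m,n}\Big(\frac{\omega}{\omega^2+\nu^2}\Big)_{mn}u_m(x)\otimes u_n(y),\qquad \nu\in\tfrac{2\pi}\beta\Z .
\]
A sequence of baths \emph{converges to} $W$ if $W^{(n)}_\nu\to W_\nu$ in $C^\infty_{\rm loc}$ for each $\nu$, and $(1+\nu^2)W^{(n)}_\nu$ is bounded in $C^\infty_{\rm loc}$ uniformly in $n,\nu$.
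\end{definition}

For an operator $K$ acting on a bath, and possibly on particles, put
\[
\cP(K)=\beta^{-1}\log\big(\Tr e^{-\beta K}/\Tr e^{-\beta H_\omega}\big).
\]
This is a convex decreasing function of $K$.

The cutoff $\chi(k)$ is real, smooth, radial and compactly supported, and equals a constant $e>0$ near the origin. The physical relation $e^2=4\pi\alpha$ will not be needed. We choose the unit of length so that $\chi(k)=0$ for $|k|\ge2$. On the torus of side $L$ take a real orthonormal basis $e_m$ of the divergence-free sine and cosine waves with $0<|k_m|\le2$. The \emph{Maxwell bath} is given by
\[
\omega={\rm diag}|k_m|,\qquad \fb=\sum_m|k_m|^{-1/2}Q_me_m,\qquad A=\chi(p)\fb,
\]
and its energy is denoted by $H_f$. The integral of $|\curl\fb|^2$ over the torus is $\langle Q,\omega Q\rangle$. The omitted modes are uncoupled and would cancel in $\cP$. As $L\to\infty$ this bath converges to
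\begin{equation}\label{W}
W_\nu(x,y)=\int\frac{\chi(k)^2\,\Pi_k}{k^2+\nu^2}\,e^{ik\cdot(x-y)}\frac{dk}{(2\pi)^3},
\end{equation}
where $\Pi_k$ is the projection onto $k^\perp$.

The shape $\Omega$ is a nonempty bounded open set with $|\partial\Omega|=0$. The applied field is $h=\curl a$, with $a\in C_c^\infty(\R^3;\R^3)$; it may in particular be constant near $\overline\Omega$. Put $a_R(x)=Ra(x/R)$ and $h_R=\curl a_R$. Let $\Aex$ be $ea_R$ or, more generally, any smooth potential with
\begin{equation}\label{aex}
\|\Aex-ea_R\|_{C^2(\R^3)}\to0\qquad(R\to\infty).
\end{equation}
For particles in $R\Omega$ let $H=T(A+\Aex)+V+H_f$. As in \cite{LLo} we remove the torus first, and define
\begin{equation}\label{FG}
F_R(N)=-\lim_{L\to\infty}\cP(H|_N),\qquad G_R(\mu)=-\lim_{L\to\infty}\cP(H-\mu\cdot N).
\end{equation}
These limits exist by Proposition \ref{currents} and Corollary \ref{global}; a priori we allow $F_R=+\infty$.

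\subsection{Elimination of the field}

\begin{proposition}\label{currents}
Fix finitely many particles, divided into groups. Each group has its own container, and Coulomb forces act within groups. Couple all particles to baths converging to $W$, and to smooth external potentials converging in $C^\infty_{\rm loc}$. Then $\Tr e^{-\beta H}/\Tr e^{-\beta H_\omega}$ converges, and the limit depends on the baths only through $W$.
\end{proposition}

\begin{proof}
By the Feynman--Kac--It\^o formula \cite{Si}, the ratio is a fixed linear combination, over permutations $\pi$ of identical particles, of
\[
\int d\mathcal W_\pi(X)\,e^{-\int_0^\beta V(X_t)dt}\;\mathbb E\big[e^{iC^X(A+\Aex)}\,{\rm tr}_{\rm spin}(\pi S^X)\big].
\]
Here $\mathcal W_\pi$ is the finite measure of Brownian bridges from $x$ to $\pi x$ that stay in their containers, integrated over $x$. The factor containing $V$ is integrable, since $V$ is of Kato class. Under $\mathbb E$ the field $A(t,x)$ is centred Gaussian with covariance $\beta^{-1}\sum_\nu e^{i\nu(t-t')}W_\nu(x,y)$. The current is
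\[
C^X(f)=\sum_jz_j\int_0^\beta f(t,X^j_t)\cdot dX^j_t .
\]
For $\Aex$ it is taken in the Stratonovich sense, and for $A$ we may use It\^o's integral because $\dv A=0$. Finally, $S^X$ is the time-ordered exponential of $-(2m_0)^{-1}\sum_j\sigma_j\cdot\curl(A+\Aex)(t,X^j_t)$.

Multiply $W_\nu$ in both variables by a fixed cutoff equal to one near the containers, and write the result as $\iint e^{ikx+ik'y}\widehat W_\nu(k,k')\,dk\,dk'$. Let $C(k,\nu)\in\mathbb C^3$ be the value of a current on $e^{ikx+i\nu t}$ times the three unit vectors. As in \cite{GL}, set
\[
\langle C,C'\rangle_W=\beta^{-1}\sum_\nu\iint C(k,\nu)\cdot\widehat W_\nu(k,k')\,C'(k',-\nu)\,dk\,dk' .
\]
Given $X$, the variables $C^X(A)$ and $\curl A(t,X^j_t)$ are jointly Gaussian. Their covariances are the values of this form on $C^X$ and on the functionals $f\mapsto\curl f(t,X_t^j)$.

A bridge is a Brownian motion plus a drift whose total variation is square integrable. Hence the second moments of $C^X(k,\nu)$ are bounded uniformly in $k,\nu$. Convergence of the baths gives
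\[
\sum_\nu\iint(1+|k|)(1+|k'|)\,|\widehat W^{(n)}_\nu-\widehat W_\nu|\,dk\,dk'\to0 .
\]
So all these covariances converge in $\mathcal W_\pi$-measure, uniformly in the times, to limits determined by $W$. The external phase converges in measure as well.

Expand $S^X$ in its Dyson series. The expectation of the $j$th term is a time integral of a continuous function of the covariances, and it is bounded by $C^j/\sqrt{j!}$ uniformly in $X$ and $n$. Dominated convergence completes the proof.
\end{proof}

\subsection{Trace inequalities}

The following tools are used in a similar way in \cite{LLo}.

\begin{lemma}\label{trace}
\begin{enumerate}
\item[(1)] If $K\ge J^*K'J$ for an isometry $J$, then $\Tr e^{-\beta K}\le\Tr e^{-\beta K'}$.
\item[(2)] Let $K_1$ act on a space of vector-valued functions of a variable $y$, and let $K_2(y)$ act on a further tensor factor. Then
\[
\Tr e^{-\beta(K_1+K_2)}\le\Tr e^{-\beta K_1}\,\sup_y\Tr e^{-\beta K_2(y)}.
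\]
\item[(3)] If $\omega\le3$ and $0\le\Lambda\le(1-\eps)\omega$, then $\cP(H_\omega-\frac12\langle Q,\Lambda Q\rangle)\le C\eps^{-1}\Tr(\omega^{-1}\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the min-max principle, and (2) is the Golden--Thompson inequality followed by a partial trace. In (3), Gaussian integration gives the ratio of traces as
\[
\prod_\nu\det\big(1-\Lambda^{1/2}\omega(\omega^2+\nu^2)^{-1}\Lambda^{1/2}\big)^{-1/2}.
\]
Now use $-\log(1-x)\le x/\eps$ for $0\le x\le1-\eps$, and $\sum_\nu\omega(\omega^2+\nu^2)^{-1}=\frac\beta2\coth\frac{\beta\omega}2\le C\omega^{-1}$.
\end{proof}

Consider the torus modes with $|k_m|\le2\kappa$, and a weight $w\ge0$ whose $L$-periodization is at most $1-\eps$. There are at most $C\kappa^3L^3$ such modes, and $|\curl e_m|^2\le2|k_m|^2L^{-3}$. Thus (3) gives
\begin{equation}\label{borrow}
\cP\Big(H_\omega-\frac12\int_{\R^3}w\,|\curl\fb|^2\Big)\le C\eps^{-1}\kappa^3\int_{\R^3}w .
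\end{equation}
The same holds with $\chi(p)\fb/\|\chi\|_\infty$ in place of $\fb$.

\section{Stability in a smooth magnetic field}

For $y\in\Z^3$ let $C_y=y+(-1,1)^3$. For a container $D$ let $Y(D)=\{y:C_y\cap D\ne\emptyset\}$. For a smooth classical potential $A$ with $B=\curl A$ put
\[
M_y(A)=1+\sup_{y+[-2,2]^3}(|B|+|\nabla B|),\qquad U_D(A)=\sum_{y\in Y(D)}M_y(A)^2 .
\]
That smoothness of $B$ removes all restrictions on the charges is due to Fefferman, Fr\"ohlich and Graf \cite{FFG}. We need a version for traces over Fock space.

\begin{proposition}\label{stab}
For particles in $D$, $0\le\gamma\le1$, $1\le c_0\le2$ and $\lambda\ge1$,
\begin{align}
\beta^{-1}\log\Tr e^{-\beta(\frac14T(A)+c_0V^\gamma-\lambda\cN)}&\le C_\lambda\sum_{y\in Y(D)}M_y(A)^{29/15},\label{stab1}\\
\beta^{-1}\log\Tr e^{-\beta(T(A)+\lambda\cN)}&\le Ce^{-\beta\lambda}U_D(A).\label{stab2}
\end{align}
In particular, the right hand side of (\ref{stab1}) is at most $\delta U_D(A)+C_{\lambda,\delta}|Y(D)|$ for every $\delta>0$.
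\end{proposition}

\begin{proof}
Let $\varrho(x)$ be the distance from $x$ to the nearest nucleus, $d_i$ the distance from nucleus $i$ to the nearest other nucleus, and $k_y$ the number of nuclei in $y+[-2,2]^3$.

\step{Electrostatic bound}
For nuclei of equal charge $Z$, the Lieb--Yau inequality (\cite{LY}, in the form of \cite[Theorem 1]{HLS}) reads
\[
\alpha^{-1}V\ge-\big(Z+\sqrt{2Z}+\tfrac12\big)\sum_{\rm electrons}\varrho(x_j)^{-1}+\frac{Z^2}4\sum_id_i^{-1}.
\]
In general take $Z=\max z_s$. As in the concavity argument of \cite{DL}, keep nucleus $i$ independently with probability $z_i/Z$ and give it charge $Z$. Next cut space by a Poisson process of planes which misses a segment of length $d$ with probability $e^{-\gamma d}$. The expected sum of the Coulomb energies within the resulting regions is $V^\gamma$.

Apply the inequality in each region. Distances to the nearest nucleus only increase. With probability at least $Z^{-2}e^{-d_i}$, nucleus $i$ and its nearest neighbour are both kept and lie in one region. With $\tilde d_i=\min(d_i,1)$ we have $e^{-d_i}/d_i\ge1/\tilde d_i-1$. The balls of radii $\tilde d_i/2$ about the nuclei are disjoint, so H\"older's inequality gives $\sum1/\tilde d_i\ge ck_y^{4/3}$ for the nuclei counted by $k_y$. Therefore
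\begin{equation}\label{elec}
c_0V^\gamma\ge-c_2\sum_{\rm electrons}\varrho(x_j)^{-1}+\sum_{y\in Y(D)}\big(ck_y^{4/3}-Ck_y\big).
\end{equation}

\step{The electrons}
Fix the nuclei and let $\mathsf D=\sigma\cdot(p+A)$. Consider electrons with one-body energy $\mathsf h=c_1\mathsf D^2-c_2/\varrho$, where $c_1=1/8m_0$, and chemical potential $\lambda_0$. With $x_-=\max(-x,0)$,
\[
\beta^{-1}\log(1+e^{-\beta x})=\int(x-E)_-\,m(dE),\qquad m(dE)=\frac{\beta\,dE}{4\cosh^2(\beta E/2)},
\]
and $m$ is a probability measure. Let $\mathsf h_y$ be $\mathsf h$ with Dirichlet conditions on $C_y$. By IMS localization, $\beta^{-1}$ times the logarithm of the electronic partition function is at most $\sum_y\pi_y$, where
\[
\pi_y=\int\Tr(\mathsf h_y-C-\lambda_0-E)_-\,m(dE).
\]
Lemma \ref{cell} below gives, for any $1\le t\le M_y^{2/3}$ and a suitable constant $C_1$,
\begin{equation}\label{piy}
\pi_y\le Ck_yM_y^{3/2}t^{-2}+\begin{cases}C_\lambda\,t\,M_y^{4/3}&\text{if }\lambda_0\le\lambda,\\ Ce^{-\beta t}M_y^{4/3}&\text{if }\lambda_0\le-C_1t.\end{cases}
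\end{equation}

\step{Conclusion}
Apply Lemma \ref{trace}(2) with the nuclear positions as variable. For $K_1$ take a quarter of the nuclear kinetic energy plus the number of nuclei. The diamagnetic inequality gives $\log\Tr e^{-\beta K_1}\le C|D|$. By (\ref{elec}) and (\ref{piy}) with $t=M_y^{3/5}$, the contribution of $y$ to the logarithm of the other factor is at most $\beta$ times
\[
C_\lambda M_y^{29/15}+C_\lambda k_yM_y^{3/10}-ck_y^{4/3}\le C'_\lambda M_y^{29/15}.
\]
This proves (\ref{stab1}). The left hand side of (\ref{stab2}) is at most $Ce^{-\beta\lambda}$ times the sum of the one-body heat traces. For nuclei these are at most $C|D|$. For electrons use $x\le2\log(1+x)$ on $[0,1]$ and (\ref{piy}) without nuclei.
\end{proof}

It remains to prove the eigenvalue estimate.

\begin{lemma}\label{cell}
With $M=M_y(A)$, $1\le t\le M^{2/3}$ and $E\in\R$,
\[
\Tr(\mathsf h_y-E)_-\le C(E+Ct)_+(1+E_+)^{3/2}M^{4/3}+Ck_yM^{3/2}t^{-2}.
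\]
\end{lemma}

\begin{proof}
Localize in balls of radius $M^{-1/3}$ centred in $C_y$, at a cost $CM^{2/3}$. In each ball, $A$ is gauge equivalent to the potential $A_0$ of a constant field of strength at most $M$, plus a remainder bounded by $CM^{1/3}$. So there $\mathsf D^2\ge\frac12\mathsf D_{A_0}^2-CM^{2/3}$. Summation over Landau levels bounds the diagonal of $(\mathsf D_{A_0}^2-E')_-$ by $C(ME'^{3/2}+E'^{5/2})$. Hence, on $C_y$,
\[
\Tr(\mathsf D^2-2E')_-\le C(ME'^{3/2}+E'^{5/2})\qquad\text{for }E'\ge M^{2/3}.
\]
It follows that, for every $E'\ge0$, the number of eigenvalues of $\mathsf D^2$ below $E'$ is at most $C(M^{4/3}+ME'^{1/2}+E'^{3/2})$.

Since $\mathsf D^2\ge(t/M)\mathsf D^2\ge(t/M)(p+A)^2-t$, we have
\[
\mathsf h_y-E\ge\Big[\frac{c_1}2\mathsf D^2-E-Ct\Big]+\Big[\frac{c_1t}{2M}(p+A)^2-c_2(\varrho^{-1}-t)_+\Big].
\]
The eigenvalue count bounds the negative part of the first bracket by the first term of the claim. For the second bracket use the Lieb--Thirring inequality $\Tr((p+A)^2-v)_-\le C\int v_+^{5/2}$ \cite{LS}, together with $\int_{C_y}(\varrho^{-1}-t)_+^{5/2}\le Ck_yt^{-1/2}$.
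\end{proof}

\begin{corollary}\label{global}
There is $\delta_1>0$ such that, for the Maxwell bath with $L$ large,
\begin{equation}\label{glob1}
\cP(H_f-\delta U_D(A))\le C\delta|Y(D)|\qquad(0<\delta\le\delta_1).
\end{equation}
For $D=R\Omega$, $U=U_D(A+\Aex)$ and $\gamma,c_0,\lambda$ as above,
\begin{equation}\label{glob2}
\cP\big(T(A+\Aex)+c_0V^\gamma-\lambda\cN+H_f-\tfrac14\delta_1U\big)\le C_\lambda R^3 .
\end{equation}
\end{corollary}

\begin{proof}
The field $A$ is reproduced by convolution with a fixed Schwartz function. Thus $U_D(A)\le2|Y(D)|+C\int w|\curl A|^2$, with $w(x)=\sum_{y\in Y(D)}(1+|x-y|)^{-4}$. Now (\ref{glob1}) follows from (\ref{borrow}) with $\kappa=1$ and $\eps=\frac12$. For (\ref{glob2}) apply Lemma \ref{trace}(2) with $K_1=H_f-\frac12\delta_1U$, and use (\ref{stab1}) and $U\le2U_D(A)+CR^3$.
\end{proof}

As $\lambda$ is arbitrary, the sum over $N$ in the grand partition function converges uniformly in $L$. This justifies the second limit in (\ref{FG}).

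\section{The free energy of a tile}

\subsection{Splitting the field}

We use three small numbers $\eps,\kappa,\eta$ and a large integer $\ell$. They are chosen in this order, and $R$ is taken large afterwards. The symbol $\err$ stands for nonnegative functions of these four parameters such that
\[
\limsup_{\eps\to0}\,\limsup_{\kappa\to0}\,\limsup_{\eta\to0}\,\limsup_{\ell\to\infty}\,\err=0 .
\]
Constants $C$ are independent of the four parameters unless a subscript says otherwise. Both $C$ and $\err$ are locally uniform in $\mu$, and $\err$ depends on $\Omega,a$ only through a constant factor.

Cut the cube $[0,\ell]^3$ into six simplices by the planes $x_i=x_j$, and repeat periodically. These simplices are the \emph{tiles}. For a tile $\Delta$ put
\[
r=\eta\ell,\qquad\Delta^j=\{x\in\Delta:\dist(x,\partial\Delta)>jr\},\qquad S_\Delta=\Z^3\cap\Delta^1 .
\]

Write $\chi^2=\chi_<^2+\chi_>^2$ with smooth radial functions, where $\chi_<(k)=e\chi_1(k/\kappa)$. Here $\chi_1$ is fixed, equals one for $|k|\le1$, and vanishes for $|k|\ge2$. The \emph{soft bath} is the Maxwell bath with cutoff $\chi_<$ and modes $|k_m|\le2\kappa$. Its potential is $\varphi*\fb$, where $\varphi$ is the kernel of $\chi_<(p)$. Let $\varphi_r(x)=\varphi(x)\chi_1(2x/r)$, which is supported in $|x|\le r$.

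Choose a smooth even $2\pi\Z^3$-periodic function $\varpi(k)$ with values in $[\kappa/2,3]$, equal to $|k|$ for $\kappa\le|k|\le2$. It defines a convolution operator $\varpi$ on $\ell^2(\Z^3;\R^3)$ with rapidly decaying entries. For finite $S\subset\Z^3$ the \emph{lattice bath} has as matrix the compression $\varpi_S$, energy $H_S$, and potential
\[
A_S(x)=\sum_{v\in S}u(x-v)Q_v,\qquad u(x)=\int\chi_>(k)|k|^{-1/2}\Pi_ke^{ik\cdot x}\frac{dk}{(2\pi)^3}.
\]
As $S\uparrow\Z^3$ the compressions converge strongly. By Parseval's identity the lattice baths therefore converge to (\ref{W}) with $\chi_>$ in place of $\chi$. Covariances add under direct sums. \emph{By Proposition \ref{currents}, at fixed particle numbers we may thus replace the Maxwell bath by the sum of the soft bath and the lattice bath of a large box $S$.} The lattice may also be moved rigidly, since (\ref{W}) is Euclidean invariant.

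For a classical potential $b\in H^1_{\rm loc}$ and particles in $\Delta^2$ define
\begin{gather*}
T_\Delta=T(\varphi_r*b+A_{S_\Delta}),\qquad K_\Delta(b)=T_\Delta+V+H_{S_\Delta},\\
I_\Delta=\int_\Delta|\curl b|^2,\qquad X_\Delta=|\Delta|+I_\Delta .
\end{gather*}
Confining the particles further to $\Delta^6$, set
\[
P_\Delta(b)=\cP(K_\Delta(b)-\mu\cdot N).
\]
By gauge invariance this depends only on $\curl b$ in $\Delta$. It is convex in $\mu$ and covariant under translations by $\ell\Z^3$.

\begin{lemma}\label{apriori}
For particles in $\Delta^2$, $\lambda\ge1$ and $\delta>0$,
\begin{equation}\label{ap1}
\cP\big(\tfrac14(T_\Delta+H_{S_\Delta})+V^1-\lambda\cN\big)\le\delta I_\Delta+C_{\lambda,\delta}|\Delta| .
\end{equation}
Consequently, for particles in $\Delta^6$,
\begin{gather}
0\le P_\Delta(b)\le\delta I_\Delta+C_\delta|\Delta|,\label{ap2}\\
\cP\big((1-\eps)(T_\Delta+H_{S_\Delta})+V-\mu\cdot N\big)\le P_\Delta(b)+C\eps X_\Delta.\label{ap3}
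\end{gather}
\end{lemma}

\begin{proof}
We have $|\varphi_r|+|\nabla\varphi_r|\le C\kappa^3(1+\kappa|x|)^{-4}$. The field $\curl A_{S_\Delta}$ has Fourier support in $|k|\le2$, and its squared $L^2$ norm is at most $C\langle Q,\varpi Q\rangle\le C(H_{S_\Delta}+|\Delta|)$. By Young's and Sobolev's inequalities,
\[
U_{\Delta^2}(\varphi_r*b+A_{S_\Delta})\le CX_\Delta+C\langle Q,\varpi Q\rangle .
\]
Use Lemma \ref{trace}(2) with $K_1=\frac14H_{S_\Delta}-\frac1{16}\langle Q,\varpi Q\rangle\ge\frac18H_{S_\Delta}-C|\Delta|$, and (\ref{stab1}). Dividing a frequency by $8$ multiplies its partition function by at most $8$, so (\ref{ap1}) follows.

The kernel $(1-e^{-|x|})/|x|$ is bounded and positive definite, whence $V\ge V^1-C\cN$. This gives the upper bound in (\ref{ap2}), and the empty sector gives the lower bound. Finally, (\ref{ap3}) follows from convexity of $\cP$ between the prefactors $1$ and $\frac12$.
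\end{proof}

The next lemma controls the tails of $\varphi$ and $u$. Put $w_\Delta(x)=(1+\dist(x,\Delta)/\ell)^{-4}$. Then $\sum_\Delta w_\Delta\le C$ and $\int w_\Delta\le C|\Delta|$.

\begin{lemma}\label{tails}
Let at most $\ell^5$ particles lie in $\Delta^j$, with $j=2$ or $6$. Let $b\in H^1_{\rm loc}$ be the sum of a periodic and a compactly supported field. Suppose that $(Q_v)_{v\in S_\Delta}$ and $(Q'_v)_{v\in S}$ agree within distance $r$ of $\Delta^j$. Then, after a gauge transformation depending only on $b$, each of the operators
\[
T\big(\varphi_r*b+A_{S_\Delta}(Q)\big),\qquad T\big(\varphi*(b-a_R)+A_S(Q')+\Aex\big)
\]
is at most $1+\ell^{-1}$ times the other, plus
\[
\ell^{-2}\Big(1+\int w_\Delta|\curl b|^2+\sum_{v\in S_\Delta}|Q_v|^2+\sum_{v\in S}w_\Delta(v)|Q'_v|^2\Big).
\]
\end{lemma}

\begin{proof}
Since $\chi_<=e$ near the origin, $\Aex-\varphi*a_R\to0$ uniformly as $R\to\infty$. On the convex set $\Delta^j$, the Poincar\'e gauge replaces $(\varphi-\varphi_r)*b$ by a potential bounded by $C\ell\sup|(\varphi-\varphi_r)*\curl b|$. The functions $\varphi$ and $u$ are of Schwartz class, and only their values at distance at least $r/2$ enter the difference of the two potentials. By the Cauchy--Schwarz inequality, the square of this difference is at most $\ell^{-10}$ times the bracket, once $\ell$ and then $R$ are large. Now apply $|x+y|^2\le(1+\ell^{-1})|x|^2+(1+\ell)|y|^2$ to each particle.
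\end{proof}

We also need to compare free partition functions. For matrices $\omega\ge\kappa/4$, the function $\zeta(\omega)=\log\Tr e^{-\beta H_\omega}=-\Tr\log(1-e^{-\beta\omega})$ lies between $0$ and $C_\kappa$ times the dimension. It is $C_\kappa$-Lipschitz in trace norm, and the trace norm is at most the sum of the moduli of the entries. Let $\cT$ be a finite family of tiles, let the box $S$ contain their sites, and put $S'=S\setminus\bigcup_{\cT}S_\Delta$. Then
\begin{equation}\label{free}
\Big|\zeta(\varpi_S)-\zeta(\varpi_{S'})-\sum_{\Delta\in\cT}\zeta(\varpi_{S_\Delta})\Big|\le C_\kappa\ell^2|\cT| .
\end{equation}

\subsection{Screened states}

Electric flux can be cancelled by a thin layer of additional particles. The construction rests on Newton's theorem, as in \cite{LLe}, and is close in spirit to the screening of \cite{SS}.

\begin{definition}
A \emph{block} for $(\Delta,b)$ is a state $\Gamma$ of the lattice bath $S_\Delta$ and of particles in $\Delta^2$, with fixed numbers $n$, $|n|\le\ell^5$, such that the Coulomb potential of its mean charge density vanishes outside $\Delta$. In particular $n$ is neutral. Its \emph{size} is $|n|+\Tr\Gamma(T_\Delta+H_{S_\Delta})$, and its \emph{free energy} is
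\[
f(\Gamma)=\Tr\Gamma K_\Delta(b)+\beta^{-1}\Tr\Gamma\log\Gamma+\beta^{-1}\zeta(\varpi_{S_\Delta}).
\]
\end{definition}

The \emph{empty block} is the Gibbs state of $H_{S_\Delta}$ without particles. It has $f=0$ and size at most $C|\Delta|$.

\begin{proposition}\label{blocks}
\begin{enumerate}
\item[(1)] For every $b$ and $\mu$ there is a block of size at most $CX_\Delta$ with $f(\Gamma)-\mu\cdot n\le-P_\Delta(b)+\err X_\Delta$.
\item[(2)] For every $b$ and every neutral $n$ with $|n|\le C_0|\Delta|$ there is a block with numbers $n$ whose size and free energy are at most $CX_\Delta$. Here $C$ depends on $C_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $X=X_\Delta$. If $I_\Delta>\ell^4$, the empty block suffices, by (\ref{ap2}) with $\delta=\eps$. So assume $X\le2\ell^4$.

\step{An unscreened state}
By (\ref{ap1}), the sectors with $|n|>CX$ carry at most half of the trace defining $P_\Delta$. The number of other sectors is polynomial in $\ell$. So one of them has a Gibbs state $\Gamma_0$, with particles in $\Delta^6$, such that
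\[
f(\Gamma_0)-\mu\cdot n\le-P_\Delta(b)+C\log\ell\le C\log\ell .
\]
Let $q$ be its mean charge density, and put $\cD(q,q')=\frac\alpha2\iint q(x)q'(y)|x-y|^{-1}dx\,dy$ and $\cD(q)=\cD(q,q)$. Let $j_1$ be a smooth radial probability density in the unit ball, and $j_r(x)=r^{-3}j_1(x/r)$. The kernel of $V-V^1$ has Fourier transform proportional to $k^{-2}(1+k^2)^{-1}$. Jensen's inequality thus gives $\Tr\Gamma_0(V-V^1)\ge c\,\cD(q*j_1)-C|n|$. Using $\Gamma_0$ in the Gibbs variational principle for (\ref{ap1}), with $\lambda$ large, we find
\begin{equation}\label{size}
|n|+\Tr\Gamma_0(T_\Delta+H_{S_\Delta})+\cD(q*j_1)\le CX .
\end{equation}

\step{The screening charge}
Let $-\nu$ be the balayage of $q$ onto $\partial\Delta^4$. The potentials of $q+\nu$ and $q*j_1+\nu$ vanish off $\Delta^4$. Hence $\cD(q,\nu)=-\cD(\nu)$ and $\cD(\nu)\le\cD(q*j_1)$. The density $\sigma=\nu*j_r$ is supported in the shell $\overline{\Delta^3}\setminus\Delta^5$. By Newton's theorem the potential of $q+\sigma$ vanishes outside $\Delta$, and
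\begin{equation}\label{gain}
2\cD(q,\sigma)+\cD(\sigma)\le2\cD(q,\nu)+\cD(\nu)\le0 .
\end{equation}
Moreover, $\|\sigma\|_\infty\le C\cD(\nu)^{1/2}\|\nabla j_r\|_2\le CX^{1/2}r^{-5/2}\le C_\eta\ell^{-1/2}$.

Let $\rho_+$ be $\sigma_+/z_1$ plus the least nonnegative constant on the shell that makes its integral $n_+$ an integer. Let $\rho_-=z_1\rho_+-\sigma\ge0$. Its integral $n_-$ is an integer too, since $\int\sigma=-z\cdot n$. Both densities are at most $C_\eta\ell^{-1/2}$.

\step{Adding particles}
Choose independently $n_+$ points with law $\rho_+/n_+$ and $n_-$ points with law $\rho_-/n_-$. Put a nucleus of species $1$ at each of the former, and an electron at each of the latter. Each new particle occupies a fixed smooth radial orbital, scaled to a ball of radius $d$, where $d$ is the minimum of $1$ and half the distance to the nearest other point. We multiply the orbital by the phase that puts $\varphi_r*b$ in the Poincar\'e gauge on this ball. The balls are disjoint and lie in $\Delta^2\setminus\Delta^6$. Let $\Gamma$ be the average over the points of the product of $\Gamma_0$ with these orbitals, symmetrized according to the statistics.

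By concavity the entropy has not decreased. By Newton's theorem the new particles interact like point charges, so $\Gamma$ is a block. For the same reason the added Coulomb energy is the left hand side of (\ref{gain}) minus nonnegative diagonal terms.

The kinetic energy of a new particle is at most $Cd^{-2}$ plus $C$ times the supremum over its ball of $|\varphi_r*\curl b|^2+\Tr\Gamma_0|A_{S_\Delta}|^2$. The mean of $d^{-2}$ is bounded, because $|x|^{-2}$ is locally integrable. By (\ref{size}) and the bound on $\rho_\pm$, the added kinetic energy and particle number are at most $C_{\kappa,\eta}\ell^{-1/2}X$. This proves (1).

\medskip
(2) Call an \emph{atom} a nucleus of species $s$ together with $z_s$ electrons, in radial orbitals supported in disjoint concentric shells. Its potential vanishes outside the outer shell. A neutral $n$ is a sum of atoms. Place them in disjoint balls of a fixed radius in $\Delta^2$, with phases as above, and put the bath in its Gibbs state. The covariance of $Q$ is then at most $C\varpi_{S_\Delta}^{-1}$. Extended by zero, this matrix is at most $C\varpi^{-1}$. So $\Tr\Gamma|A_{S_\Delta}(x)|^2\le C\int\chi^2k^{-2}dk$, uniformly in $\kappa$, and the bounds follow.
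\end{proof}

\section{Existence of the thermodynamic limit}

\subsection{The variational principle}

Let $\cB$ be the space of divergence-free fields in $L^2(\R^3;\R^3)$. For a convex function $g$ with $g(B)=\frac12|B|^2+o(|B|^2)$ at infinity, define
\[
\cE[g](B)=\int_\Omega\big(g(B)-\tfrac12|B|^2\big)+\frac12\int_{\R^3}|B-h|^2,\qquad\cG[g]=\min_{B\in\cB}\cE[g](B).
\]
The minimum exists, because $\cE[g]$ is convex, continuous and coercive. We can now state our main result.

\begin{theorem}\label{main}
Assume the conditions of Section 2.1. For every $\beta>0$ and $\mu$ there is a unique convex function $g_\mu$ on $\R^3$, with $g_\mu(B)=\frac12|B|^2+o(|B|^2)$ at infinity, such that for all $\Omega$ and $a$
\begin{equation}\label{mainG}
\lim_{R\to\infty}R^{-3}G_R(\mu)=\cG[g_\mu].
\end{equation}
It is radial in $B$ and concave in $\mu$. If $N_R$ is neutral and $R^{-3}N_R\to\bar n$ with all $\bar n_s>0$, then
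\begin{equation}\label{mainF}
\lim_{R\to\infty}R^{-3}F_R(N_R)=\sup_\mu\big(\cG[g_\mu]+\mu\cdot\bar n\big).
\end{equation}
\end{theorem}

The proof compares $G_R$ with the classical functional
\[
\Phi_R(b)=\frac12\int_{\R^3}|\curl b-h_R|^2-\sum_{\Delta\subset R\Omega}P_\Delta(b),
\]
defined for compactly supported $b\in H^1$. The lower bound is contained in Propositions \ref{decouple} and \ref{lower}, and the upper bound in Proposition \ref{upper}. Proposition \ref{homog} computes the limit of $R^{-3}\inf\Phi_R$, and Section 5.5 puts these together. Note that by (\ref{ap2})
\begin{equation}\label{coercive}
\Phi_R(b)\ge\tfrac18\|\curl b\|_2^2-CR^3,\qquad\Phi_R(a_R)\le0 .
\end{equation}

\subsection{Lower bounds}

Let $D=R\Omega$. Let $\tau x=O(x+y)$ be a rigid motion, with $(O,y)$ uniformly distributed in $SO(3)\times[0,\ell]^3$. Consider the system with one group of at most $\ell^5$ particles in each container $D\cap\tau\Delta^6$. Coulomb forces act only within groups, but all groups share the Maxwell bath and $\Aex$. Let $G_R^\tau$ be its grand potential, defined as in (\ref{FG}).

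\begin{proposition}\label{decouple}
We have $-CR^3\le G^\tau_R\le0$ and $G_R\ge\int G_R^\tau\,d\tau-\err R^3$.
\end{proposition}

\begin{proof}
The sets $Y(D\cap\tau\Delta^6)$ are disjoint. So the first claim follows like (\ref{glob2}), uniformly in $L$ and $\tau$. For the second we adapt the averaging method of \cite{CLY,GS}, leaving corridors between the tiles.

\step{The Coulomb energy}
Choose a periodic family $\theta_\Delta\in C_c^\infty(\Delta^6)$, equal to one on $\Delta^7$, such that $\theta_0=(1-\sum\theta_\Delta^2)^{1/2}$ is smooth and all gradients are at most $C/r$. We take it to be the dilate of such a family for $\ell=1$. Define $\Theta_\eta$ by
\[
\Theta_\eta(|x-x'|/\ell)=\int\sum_\Delta\theta_\Delta(\tau^{-1}x)^2\theta_\Delta(\tau^{-1}x')^2\,d\tau,
\]
and define $\Theta_0$ in the same way with the indicator functions of the tiles.

A simplex meets each of its translates in a homothetic simplex. Hence, as observed in \cite{GS}, $\Theta_0(t)$ is an average of functions $(1-ct)_+^3$. So $-\Theta_0'$ is convex and decreases to zero, and its cosine transform is nonnegative.

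As $\eta\to0$ with $\ell=1$, the functions $\theta_\Delta^2$ tend to $1_\Delta$ in $L^1$ and have bounded variation uniformly. The gradients of their autocorrelations are therefore bounded, and converge in $L^1(\R^3)$. Define $\delta$ by $1+2\delta=(1-\eps)^{-1}$. For small $\eta$ we then have
\[
\|\Theta_\eta'-\Theta_0'\|_{L^1(0,\infty)}\le\delta,\qquad\delta_0:=1-\Theta_\eta(0)\le C\eta\le\delta .
\]
The bounded kernel $|x|^{-1}\big(1+2\delta-\Theta_\eta(|x|)-(2\delta+\delta_0)e^{-\gamma|x|}\big)$ has Fourier transform
\[
\frac{4\pi}{k^2}\Big(-\int_0^\infty\Theta_\eta'(t)\cos(|k|t)\,dt+(2\delta+\delta_0)\frac{\gamma^2}{\gamma^2+k^2}\Big).
\]
The first term in the bracket is at least $-\delta$. Two integrations by parts show that it is also at least $-C_\eta/k^2$. So the kernel is positive definite for $\gamma^2=C_\eta/\delta$. Let $V_{\rm loc}$ be $V$ with the extra factor $\Theta_\eta(|x_i-x_j|/\ell)$ in each term. After scaling we obtain, for large $\ell$,
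\begin{equation}\label{gs}
V\ge(1-\eps)V_{\rm loc}+\eps c_0V^{\gamma/\ell}-\eps\cN,\qquad c_0=1+\frac{\delta_0}{2\delta}\le2 .
\end{equation}

\step{Localization of the particles}
Let $J_\tau$ be the second quantization of the isometry $\psi\mapsto((\theta_\Delta\circ\tau^{-1})\psi)_\Delta\oplus(\theta_0\circ\tau^{-1})\psi$. It distributes the particles among the tiles and one further group, labelled $*$, which we allow to move in all of $D$. With $U=U_D(A+\Aex)$ put
\[
K_\tau=\sum_\Delta(T+V-\mu\cdot N)_{\tau\Delta}+(T+\lambda\cN)_*+H_f+\eps^2U .
\]
Choose $\lambda=\lambda(\eps)$ so that the right hand side of (\ref{stab2}) is at most $\frac12\eps^2U$. The average of $\theta_0^2$ is at most $\delta_0$. The IMS formula thus gives, for small $\eta$ and large $\ell$,
\[
\int J_\tau^*K_\tau J_\tau\,d\tau\le T+V_{\rm loc}-\mu\cdot N+H_f+\eps^2U+\eps\cN .
\]
Together with (\ref{gs}) this yields
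\[
H-\mu\cdot N\ge(1-\eps)\int J_\tau^*K_\tau J_\tau\,d\tau+\eps\big(T+c_0V^{\gamma/\ell}-\mu\cdot N-2\cN+H_f-\eps U\big).
\]
By convexity, Lemma \ref{trace}(1) and (\ref{glob2}),
\[
\cP(H-\mu\cdot N)\le(1-\eps)\int\cP(K_\tau)\,d\tau+C\eps R^3 .
\]

\step{Removing the unwanted particles}
Split the trace of $e^{-\beta K_\tau}$ according to the set of tiles with more than $\ell^5$ particles. In a fixed classical field, (\ref{stab1}) bounds the trace for such a tile by
\[
\exp\beta\big(-\ell^5+C_\eps\ell^3+\tfrac12\eps^2U_{D\cap\tau\Delta^6}\big).
\]
Apply Lemma \ref{trace}(2), with $K_2(Q)$ consisting of these tiles, the group $*$, and $\eps^2U$. Its trace is at most one. The remaining factor is at most the partition function of the tiled system. There are at most $2^{CR^3/\ell^3}$ sets of tiles. Letting $L\to\infty$ by dominated convergence, and using $G^\tau_R\le0$, we obtain the claim.
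\end{proof}

The next three propositions are stated for the tiling in its original position. They hold with the same proofs for each fixed $\tau$, when the tiles and the lattice are moved together.

\begin{proposition}\label{lower}
$G_R^{\rm id}\ge\inf\Phi_R-\err R^3$.
\end{proposition}

\begin{proof}
Let $\cT$ be the family of tiles meeting $D$, and $w=\sum_{\cT}w_\Delta$. Enlarge each container to $\Delta^6$, which increases the trace. Only finitely many particle numbers occur, so we may use the soft bath and the lattice bath of a large box $S$.

\step{Localization of the lattice field}
We use the localization in Fock space of \cite{DG}. Take functions $\xi_\Delta$, $\Delta\in\cT$, equal to one on $\Delta^2$ and zero off $\Delta^1$. Put $\xi_0=(1-\sum\xi_\Delta^2)^{1/2}$, and arrange that all gradients are at most $C/r$. Let $S_0=S\setminus\bigcup_{\cT}\Delta^2$, and let $i$ run over $\cT\cup\{0\}$.

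The entries of $\sum_i\xi_i\varpi\xi_i-\varpi$ are $-\frac12\varpi_{vv'}\sum_i(\xi_i(v)-\xi_i(v'))^2$. They vanish unless $v$ or $v'$ lies in a tile of $\cT$. Their absolute row sums are at most $C_\kappa r^{-2}w(v)\le w(v)/\ell$. Hence
\[
\varpi_S\ge\sum_i\xi_i(\varpi-w/\ell)_{S_i}\xi_i .
\]
The second quantization of the isometry $f\mapsto(\xi_if)_i$ intertwines $Q_v$ with $Q'_v=\sum_i\xi_i(v)Q_v^i$. By Lemma \ref{trace}(1) the trace increases if we replace the lattice bath by independent baths with matrices $(\varpi-w/\ell)_{S_i}$, coupled to the particles through $A_S(Q')$.

\step{Freezing the soft field}
Let $\mathsf B$ be the ball of radius $R/\eps$ about the origin. Apply Lemma \ref{trace}(2), with $K_1$ equal to the soft energy minus
\[
\frac12\int\big((1-\eps)1_{\mathsf B}+2w/\ell\big)|\curl\fb|^2 .
\]
By (\ref{borrow}) this costs $C\eps^{-4}\kappa^3R^3$, which is of the form $\err R^3$. We are left with a supremum over classical fields $\fb$, the displayed integral being added to the energy.

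Fix $\fb$, put $b=\fb+a_R$, and apply Lemma \ref{tails} in each tile. The errors containing $\curl\fb$ are absorbed by $\ell^{-1}\int w|\curl\fb|^2$. Up to $\err R^3$, those containing $Q$ are absorbed by lowering the matrices to $(\varpi-2w/\ell)_{S_i}$. On the tiles these are at least $(1-\eps)\varpi_{S_\Delta}$.

The trace now factorizes. We bound the factors of the tiles by (\ref{ap3}). Since $|S_0\setminus S'|\le C\eta R^3$, the properties of $\zeta$ give
\[
\zeta\big((\varpi-2w/\ell)_{S_0}\big)\le\zeta(\varpi_{S'})+C_\kappa(\eta+\ell^{-1})R^3 .
\]
With (\ref{free}) we arrive at
\begin{equation}\label{low1}
G_R^{\rm id}\ge\inf_{\fb\text{ smooth}}\Big\{\frac{1-\eps}2\int_{\mathsf B}|\curl\fb|^2-\sum_{\Delta\in\cT}\big(P_\Delta(b)+C\eps X_\Delta\big)\Big\}-\err R^3 .
\end{equation}

\step{Truncation}
On $\mathsf B$ pass to the gauge in which $\fb$ is divergence-free and tangential, and then subtract its mean. The inequalities of Gaffney and Hardy give
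\[
\int_{\mathsf B}|x|^{-2}|\fb|^2\le C\int_{\mathsf B}|\nabla\fb|^2\le C\int_{\mathsf B}|\curl\fb|^2 .
\]
Multiply $\fb$ by the cutoff that falls from $1$ to $0$, linearly in $\log|x|$, between the radii $R/\sqrt\eps$ and $R/\eps$. This leaves $\curl\fb$ unchanged on the tiles of $\cT$. It makes $b$ compactly supported, and multiplies the first integral in (\ref{low1}) by at most $1+C/|\log\eps|$.

The tiles of $\cT$ not contained in $D$ have total volume $o(R^3)$, and we bound their terms by (\ref{ap2}) with $\delta=\eps$. Thus
\[
G_R^{\rm id}\ge\inf_b\big\{\Phi_R(b)-\err(R^3+\|\curl b\|_2^2)\big\}.
\]
By (\ref{coercive}) only fields with $\|\curl b\|_2^2\le CR^3$ matter, and the claim follows.
\end{proof}

\subsection{Upper bounds}

\begin{proposition}\label{upper}
Let $b\in H^1$ have compact support. For each $\Delta\subset R\Omega$ let $\Gamma_\Delta$ be a block for $(\Delta,b)$, with numbers $n_\Delta$ and size at most $CX_\Delta$. Then
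\begin{equation}\label{up1}
F_R\Big(\sum n_\Delta\Big)\le\frac12\int|\curl b-h_R|^2+\sum f(\Gamma_\Delta)+\err\big(R^3+\|\curl b\|_2^2\big).
\end{equation}
In particular, there is a neutral $N$ such that
\begin{equation}\label{up2}
G_R(\mu)\le F_R(N)-\mu\cdot N\le\inf\Phi_R+\err R^3 .
\end{equation}
\end{proposition}

\begin{proof}
We use the soft and lattice baths and the Gibbs variational principle. The trial state is the product of three parts: the blocks, transformed by the gauge factors of Lemma \ref{tails}; the Gibbs state of $H_{S'}$; and the soft Gibbs state displaced by $Q^0_m=|k_m|^{1/2}\langle e_m,b-a_R\rangle$. Particles of different blocks have disjoint supports. So symmetrization is an isometry, and entropies add. The Coulomb energy between different blocks is that of their mean charges, which is zero.

The displacement raises the soft free energy by $\frac12\langle Q^0,\omega Q^0\rangle\le\frac12\int|\curl b-h_R|^2$. Up to a gradient, which we gauge away, the mean soft potential is $\varphi$ convolved with the $L$-periodization of $b-a_R$. The fluctuation about this mean is centred and independent of everything else. Its variance is at most $C\int_{|k|\le2\kappa}k^{-2}dk\le C\kappa$, so it adds at most $C\kappa\sum|n_\Delta|$ to the kinetic energy.

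Lemma \ref{tails} now replaces the kinetic energy in each tile by $T_\Delta$. On $S'$ the expectation of $|Q_v|^2$ is at most $C_\kappa$, and on the sets $S_\Delta$ it is controlled by the sizes. So the total error has the form stated in (\ref{up1}).

The expectation of $H_S-H_{S'}-\sum H_{S_\Delta}$ involves only products of means of $P_v$ and $Q_v$. These means vanish on $S'$, and distinct sets $S_\Delta$ are at least $2r$ apart. This expectation is therefore at most $\ell^{-1}\sum\Tr\Gamma_\Delta H_{S_\Delta}$. Finally (\ref{free}) compares the normalizations, and (\ref{up1}) follows.

For (\ref{up2}), take an almost minimizing $b$ and the blocks of Proposition \ref{blocks}(1), and use (\ref{coercive}).
\end{proof}

\subsection{Homogenization}

In this subsection the four parameters are fixed. The argument follows the usual pattern of nonconvex homogenization \cite{Mu,BFL}, with De Giorgi's choice of a good layer. We give it in full, because $P_\Delta$ is not an integral functional.

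\begin{proposition}\label{homog}
There is a function $\tilde g_\mu(B)$, independent of $\Omega,a$, convex in $B$ and concave in $\mu$, such that $R^{-3}\inf\Phi_R\to\cG[\tilde g_\mu]$. For every $\delta>0$,
\begin{equation}\label{growth}
(\tfrac12-\delta)|B|^2-C_\delta\le\tilde g_\mu(B)\le\tfrac12|B|^2 .
\end{equation}
\end{proposition}

\begin{proof}
For a cube $\mathsf Q$ of side $m\ell$ with vertices in $\ell\Z^3$ put
\begin{gather*}
E_{\mathsf Q}(b)=\sum_{\Delta\subset\mathsf Q}\big(\tfrac12I_\Delta-P_\Delta(b)\big),\\
g^{(m)}(B)=|\mathsf Q|^{-1}\inf_{v\in H_0^1(\mathsf Q)}E_{\mathsf Q}(\tfrac12B\times x+v),\qquad\tilde g=\inf_mg^{(m)} .
\end{gather*}
We call an almost minimizing $v$ a \emph{corrector}. Repeating a corrector periodically shows that $g^{(jm)}\le g^{(m)}$, so $g^{(m!)}\downarrow\tilde g$. Concavity in $\mu$ is clear, and (\ref{growth}) follows from (\ref{ap2}) and Jensen's inequality.

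\step{Changing boundary values}
Let $b_0$ be affine with curl $B$, let $k\ge3$ and $m\ge2k^2$. We claim that for all $b\in H^1(\mathsf Q)$
\begin{equation}\label{slice}
|\mathsf Q|\tilde g(B)\le E_{\mathsf Q}(b)+\frac Ck\int_{\mathsf Q}\big(1+|B|^2+|\curl b|^2\big)+\frac{Ck^4}{(m\ell)^2}\int_{\mathsf Q}|b-b_0|^2 .
\end{equation}
Take $k$ consecutive layers of width $\ell\lfloor m/k^2\rfloor$ along $\partial\mathsf Q$. One of them carries at most the fraction $1/k$ of $\int|\curl b|^2$. Across this layer interpolate between $b$ inside and $b_0$ outside. The terms of the inner tiles do not change. The other tiles have total volume at most $C|\mathsf Q|/k$. For each of them the old term is at least $-C|\Delta|$, and the new one is at most half the new value of $I_\Delta$. This proves (\ref{slice}).

\step{Convexity}
Let $B=tB_1+(1-t)B_2$. Choose a unit vector $\mathbf n$ and a vector $\mathbf c$ with $\mathbf n\times\mathbf c=B_1-B_2$. Add to $\frac12B\times x$ the field $\mathbf c\,y(\mathbf n\cdot x)$, where $y$ is a periodic sawtooth with slopes $1-t$ and $-t$. The curl equals $B_1$ and $B_2$ on alternating slabs. Take the period very large, and fill the slabs with cubes carrying correctors for $B_1$ and $B_2$.

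The resulting field differs from $\frac12B\times x$ by a field of bounded mean square. Apply (\ref{slice}), let $\mathsf Q$ grow, and then let $k\to\infty$. This gives $\tilde g(B)\le t\tilde g(B_1)+(1-t)\tilde g(B_2)$, up to an error that can be made arbitrarily small.

\step{The upper limit}
Let $\cB_0$ be the dense subspace of $\cB$ formed by the curls of compactly supported, continuous, piecewise affine fields. Take $B=\curl b\in\cB_0$ and start from $Rb(x/R)$. Intersect each affine piece with $R\Omega$ and fill it, up to volume $o(R^3)$, with cubes of a fixed side $m\ell$. In each cube add a corrector for the local value of $B$. Elsewhere use $P_\Delta\ge0$.

The curl of a corrector has mean zero, so the correctors contribute $o(R^3)$ to the pairing with $h_R$. Hence $\limsup R^{-3}\inf\Phi_R\le\cE[\tilde g](B)$, up to an error that is small for suitable $m$. By density the upper limit is at most $\cG[\tilde g]$.

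\step{The lower limit}
Take almost minimizers $b_R$, pass to the Coulomb gauge, and rescale them to $R^{-1}b_R(Rx)$. By (\ref{coercive}) a subsequence converges to some $b$, weakly in $\dot H^1$ and strongly in $L^2_{\rm loc}$. Let $B=\curl b$.

Let $\Omega_t$ be the union of the closed cubes $q\subset\Omega$ of the grid $t\Z^3$. In each $Rq$ apply (\ref{slice}) on a largest admissible cube. For $b_0$ take the rescaling of the affine field that has the same mean and mean gradient on $q$ as $b$. On the other tiles use (\ref{ap2}), and outside $\Omega$ use weak lower semicontinuity. Writing $(\cdot)_q$ for the mean over $q$ and using Poincar\'e's inequality, we find that the lower limit along the subsequence is at least
\begin{multline*}
\sum_q|q|\,\tilde g((B)_q)+\frac12\int_{\Omega^c}|B|^2-\int h\cdot B+\frac12\int|h|^2\\
-\frac Ck-Ck^4\sum_q\int_q|\nabla b-(\nabla b)_q|^2-C\delta-C_\delta|\Omega\setminus\Omega_t| .
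\end{multline*}
Let $t\to0$, and then $k\to\infty$ and $\delta\to0$. The expression tends to $\cE[\tilde g](B)\ge\cG[\tilde g]$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\step{The grand potential}
For the tiling moved by $\tau$, the function in Proposition \ref{homog} is $\tilde g^O(B)=\tilde g(O^{-1}B)$. Propositions \ref{decouple}--\ref{homog} and Fatou's lemma give
\[
\int\cG[\tilde g^O]\,dO-\err\le\liminf_{R\to\infty}\frac{G_R}{R^3}\le\limsup_{R\to\infty}\frac{G_R}{R^3}\le\inf_O\cG[\tilde g^O]+\err .
\]
Take any sequence of parameters, independent of $\Omega$ and $a$, along which $\eps\to0$ and $\err\to0$. By convexity and (\ref{growth}), a subsequence of the functions $\tilde g$ converges locally uniformly to a convex function $g$ satisfying (\ref{growth}). The constants in (\ref{growth}) are uniform, so in fact $\sup_B|\tilde g-g|/(1+|B|^2)\to0$.

The displayed inequalities therefore hold with $g$ in place of $\tilde g$ and without errors. Thus the continuous function $O\mapsto\cG[g^O]$ has mean equal to its minimum, so it is constant. This proves (\ref{mainG}), with any of the functions $g^O$.

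Proposition \ref{ellipsoid} below concerns only the functional $\cG$. It shows that the values of $\cG[g]$ for a ball determine $g$. So $g$ is unique, and $g^O=g$. It also follows that $\tilde g_\mu\to g_\mu$ along the whole sequence, so that $g_\mu$ is concave in $\mu$.

\step{The canonical free energy}
Let $\mathcal F$ be the right hand side of (\ref{mainF}). The lower bound follows from $F_R(N)\ge G_R(\mu)+\mu\cdot N$. For the upper bound we may assume $\mathcal F<\infty$. Fix a large number $K$ and $\delta\in(0,1)$.

We use the minimax theorem \cite{Fan}: a maximum over a compact convex set and an infimum over a convex set commute, if the function is continuous and concave in the first variable and convex in the second. It provides $B\in\cB_0$ such that
\[
\cE[g_\mu](B)+\mu\cdot\bar n\le\mathcal F+\delta\qquad\text{for all }|\mu|\le K .
\]
Taking $\mu=0$ shows that $\|B\|_2\le C$, independently of $K$.

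For this $B$ and given $\mu$, take the cubes and correctors used for the upper limit in Proposition \ref{homog}. Equip their tiles with the blocks of Proposition \ref{blocks}(1), in the same way in all cubes of one affine piece, and leave the other tiles empty. Divide the total particle numbers, and the first two terms on the right of (\ref{up1}), by $R^3$. They converge to limits $n_\mu$ and $E_\mu$, with $|n_\mu|\le C_K$.

Fix a fine finite net in the ball $|\mu|\le K$. We can choose the four parameters and a common cube size so that $E_\mu-\mu\cdot n_\mu\le\cE[g_\mu](B)+\delta$ on the net. If the net is fine enough, then
\[
\min_{\mu\in\rm net}\big(E_\mu+\mu'\cdot(\bar n-n_\mu)\big)\le\mathcal F+3\delta\qquad\text{for all }|\mu'|\le K .
\]
By the minimax theorem again, some convex combination $(n',E')$ of the pairs $(n_\mu,E_\mu)$ satisfies
\[
E'+K|\bar n-n'|\le\mathcal F+3\delta .
\]
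By (\ref{ap1}), $E'\ge-C$ independently of $K$. So $|\bar n-n'|\le C/K$. For $t=C'/K$ with a suitable $C'$, all entries of $\bar n-(1-t)n'$ are then positive and at most $Ct$.

In each affine piece, use a fraction $1-t$ of the cubes for the configurations belonging to the net, in the proportions of the convex combination. This is possible because correctors vanish on the boundaries of their cubes. For large $R$, the particles still missing from $N_R$ form a neutral vector with entries between $0$ and $CtR^3$. Distribute them evenly, as atoms, over the remaining cubes, using no correctors and the blocks of Proposition \ref{blocks}(2). Then (\ref{up1}) gives
\[
\limsup_{R\to\infty}R^{-3}F_R(N_R)\le\mathcal F+3\delta+C/K+C_K\err .
\]
Let $\err\to0$, then $\delta\to0$, and then $K\to\infty$. \hfill$\Box$

\section{Properties of the limit}

Throughout this section $\mu$ is fixed and $g=g_\mu$. We write $\cG(\Omega,h)$ for $\cG[g]$.

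\subsection{Maxwell's equations in the medium}

Let $\langle\cdot\rangle$ be the grand canonical Gibbs state at finite $L$. Let $B_{R,L}(x)$ be $h(x)+\langle\curl\fb(Rx)\rangle$ when $Rx\in[-L/2,L/2]^3$, and zero otherwise. A \emph{limiting field} is a weak $L^2$ limit of these fields along subsequences, first as $L\to\infty$ and then as $R\to\infty$.

\begin{theorem}\label{maxwell}
Limiting fields exist, and each of them minimizes $\cE[g]$. Equivalently, for each limiting field $B$ there is $\mathbf H\in L^2$ such that
\begin{equation}\label{EL}
\dv B=0,\quad\curl\mathbf H=\curl h,\quad\mathbf H\in\partial g(B)\ \text{in }\Omega,\quad\mathbf H=B\ \text{outside }\Omega .
\end{equation}
All limiting fields agree outside $\Omega$.
\end{theorem}

\begin{proof}
For $f$ square integrable on the torus put $X(f)=\int f\cdot\curl\fb$. Completing the square gives $\cP(H_f-2X(f))\le2\|f\|_2^2$. Apply Lemma \ref{trace}(2) with
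\[
K_1=\tfrac12(H_f-2X(f))+\tfrac12(H_f-\delta_1U_{R\Omega}(A)).
\]
By convexity, (\ref{stab1}) and (\ref{glob1}), we get $\cP(H-\mu\cdot N-X(f))\le\|f\|_2^2+CR^3$. Since $\cP(H-\mu\cdot N)\ge0$, the variational principle bounds $\langle X(f)\rangle$ by the same quantity. The choice $f=\frac12\langle\curl\fb\rangle$ shows that $B_{R,L}$ is bounded in $L^2$. So limiting fields exist, and they belong to $\cB$.

Let $a'\in C_c^\infty$ and $v=\curl a'$. Displace the Gibbs state by minus the projection of $a'_R$ onto the modes of the bath, and compensate by a change of the external potential. Up to a gauge transformation and a term vanishing as $L\to\infty$, the change is $\chi(p)a'_R$. The new external potential satisfies (\ref{aex}) for $a+a'$. The displacement changes only the expectation of $H_f$, so the variational principle and (\ref{mainG}) give
\[
\cG(\Omega,h+v)\le\cG(\Omega,h)-\int(B-h)\cdot v+\frac12\int|v|^2 .
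\]

Let $\cJ(B)=\int_\Omega g(B)+\frac12\int_{\Omega^c}|B|^2$, and let $\cJ^*$ be its convex conjugate on $\cB$. Then $\cG(\Omega,h)=\frac12\|h\|_2^2-\cJ^*(h)$, and the last inequality reads
\[
\cJ^*(h+v)\ge\cJ^*(h)+\int B\cdot v .
\]
Such $v$ are dense in $\cB$ and $\cJ^*$ is continuous. So $B\in\partial\cJ^*(h)$, which means that $B$ is a minimizer. Since $\cJ$ is convex and continuous on $L^2$, minimality is equivalent to the existence of a subgradient $\mathbf H$ with $\mathbf H-h\perp\cB$. This is (\ref{EL}). The last claim follows from strict convexity of the integrand outside $\Omega$.
\end{proof}

\subsection{Ellipsoids}

Let $\Omega$ be an ellipsoid and $\Pi$ the orthogonal projection onto $\cB$. For $\mathbf m\in\R^3$ the field $\Pi(1_\Omega\mathbf m)$ is constant in $\Omega$, equal to $(1-\mathsf N)\mathbf m$. The demagnetizing tensor $\mathsf N$ is positive definite with trace one. It equals $\frac13$ for a ball, and its eigenvalue along the axis of a prolate spheroid is smaller than $\frac13$ \cite{LaL}.

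\begin{proposition}\label{ellipsoid}
Let $g$ be any convex function as in Section 5.1. If $h$ equals a constant $h_0$ on the ellipsoid $\Omega$, then
\begin{equation}\label{ell}
\frac{\cG[g]}{|\Omega|}=\min_{B\in\R^3}\Big\{g(B)-\tfrac12|B|^2+\tfrac12(B-h_0)\cdot(1-\mathsf N)^{-1}(B-h_0)\Big\}.
\end{equation}
For a ball this equals $\frac34|h_0|^2-(g+\frac14|\cdot|^2)^*(\frac32h_0)$, and so it determines $g$.
\end{proposition}

\begin{proof}
The function in braces is strictly convex and coercive. At its minimizer $B_0$, the vector $\mathbf m=(1-\mathsf N)^{-1}(B_0-h_0)$ satisfies $B_0-\mathbf m\in\partial g(B_0)$. Thus $B=h+\Pi(1_\Omega\mathbf m)$ and $\mathbf H=B-1_\Omega\mathbf m$ solve (\ref{EL}), so $B$ minimizes $\cE[g]$. Since $\|\Pi(1_\Omega\mathbf m)\|_2^2=|\Omega|\,\mathbf m\cdot(1-\mathsf N)\mathbf m$, the value is (\ref{ell}).
\end{proof}

\subsection{Dependence on the shape}

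Formula (\ref{ell}) would be independent of $\mathsf N$ if $g-\frac12|B|^2$ were constant. We finally exclude this.

\begin{theorem}\label{shape}
For every $\beta$ and $\mu$ there is a uniform applied field $h_0$ in which the limiting grand potential per unit volume of a ball is strictly larger than that of any prolate spheroid with axis along $h_0$.
\end{theorem}

\begin{proof}
Let $\phi(h_0)$ be (\ref{ell}) for the ball. We first show that $\phi(0)<0$. The container holds $cR^3$ disjoint unit balls. Put an atom in each of them independently with probability $t$, and put the field in its free Gibbs state. This gives $G_R\le cR^3(Ct+\beta^{-1}t\log t)$, which is negative for small $t$.

By Lemma \ref{strong} below, $\phi(h_0)\to0$ as $|h_0|\to\infty$. The minimizer $B_0$ in (\ref{ell}) is unique, so $\phi$ is differentiable with gradient $\frac32(h_0-B_0)$. As $\phi$ is not constant, $B_0\ne h_0$ for some $h_0$. Since $g$ is radial, $h_0\neq0$ and $B_0$ is parallel to $h_0$. Inserting this $B_0$ in (\ref{ell}) for the spheroid gives a strictly smaller value.
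\end{proof}

\begin{lemma}\label{strong}
If $h=h_0$ near $\overline\Omega$, then $\cG(\Omega,h)\to0$ as $|h_0|\to\infty$.
\end{lemma}

\begin{proof}
Take $\Aex=ea_R$, $D=R\Omega$, $\bar b=e|h_0|$ and $t=\bar b^{2/5}$. In this proof the constants do not depend on $h_0$. The vector $N$ in (\ref{up2}) is neutral, so replacing $\mu$ by $\mu'=\mu+\lambda z$ does not increase the limit. Choose $\lambda=Ct$ so that $\mu'_0\le-C_1t$. We claim that for every $\delta>0$, all large $\bar b$ and all smooth $A$,
\begin{equation}\label{claim}
\beta^{-1}\log\Tr e^{-\beta(T(A+\Aex)+V-\mu'\cdot N)}\le\delta\,U_D(A).
\end{equation}
Given this, Lemma \ref{trace}(2) and (\ref{glob1}) yield $-C\delta|\Omega|\le\cG(\Omega,h)\le0$, as required.

Call $y\in Y(D)$ \emph{good} if $M_{y'}(A)\le\bar b/2$ for all $y'\in Y(D)$ with $|y'-y|_\infty\le3$, and \emph{bad} otherwise. In a cell with $M_{y'}(A)\le\bar b/2$, the component of the total field along $h_0$ is at least $\bar b/2$. A magnetic Laplacian is bounded below by any fixed component of its field. IMS localization therefore gives
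\[
T_{\rm nuclei}\ge c\,\bar b\sum_{y\ \rm good}k_y-C\sum_yk_y .
\]

Repeat the last step in the proof of Proposition \ref{stab}. For $K_1$ take $\frac12T_{\rm nuclei}$ plus $t$ times the number of nuclei, so that $\log\Tr e^{-\beta K_1}\le Ce^{-\beta t}|D|$. Use the last inequality for the other half of $T_{\rm nuclei}$. By (\ref{elec}) and the second case of (\ref{piy}), a good $y$ contributes at most
\[
Ce^{-\beta t}\bar b^{4/3}+k_y\big(C\bar b^{7/10}+Ct-c\,\bar b\big)\le Ce^{-\beta t}\bar b^{4/3}.
\]
For a bad $y$ put $M=M_y(A)+\bar b$. By the first case of (\ref{piy}), with the parameter there chosen as in Proposition \ref{stab}, it contributes at most
\[
CM^{29/15}+Ck_y(M^{3/10}+t)-ck_y^{4/3}\le CM^{29/15}\le C\bar b^{-1/15}M^2 .
\]
There are at most $C\bar b^{-2}U_D(A)$ bad sites, so their total contribution is at most $C\bar b^{-1/15}U_D(A)$. Since $U_D(A)\ge|Y(D)|\ge|D|$, this proves (\ref{claim}).
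\end{proof}

\end{document}
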